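\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\co}{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bQ}{\mathbf{Q}}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Gal}{Gal}
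\DeclareMathOperator*{\colim}{colim}

\title{Lubin--Tate theory at infinite height and the commutativity of
  the Brown--Peterson spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We fix a prime $p$ and form a limit of completed Johnson--Wilson
  spectra as the height tends to infinity. The result is an
  $E_\infty$-algebra whose homotopy groups are those of the
  Brown--Peterson spectrum, together with extra generators in degrees
  at most $-(2p-2)$. By killing these generators we show that $BP$ is
  an $E_{2p-3}$-algebra and that its $p$-completion is an $E_{2p-3}$
  $MU$-algebra. At odd primes no such $MU$-algebra is $E_{2p+2}$, and
  so the commutativity of $BP$ over $MU$ is $2p$ up to a bounded
  error.
\end{abstract}

\section{Introduction}

Lawson \cite{lawson} and Senger \cite{senger} proved that the
Brown--Peterson spectrum is not an $E_\infty$-algebra, settling a
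problem of May \cite{may}. Their papers leave a quantitative question
in its place (\cite[\S 1.3]{lawson}, \cite[\S 1.3]{senger}).
\begin{prob}
  \label{prob:main}
  Let $c(p)$ be the largest $n$ such that the $p$-local spectrum $BP$
  is an $E_n$-algebra, and let $c_{MU}(p)$ be the largest $n$ such
  that its $p$-completion is an $E_n$ $MU$-algebra. How do these
  numbers depend on $p$?
\end{prob}
We will show that both numbers are at least $2p-3$, and that
$c_{MU}(p) \leq 2p+1$ at odd primes. This determines $c_{MU}(p)$ to
within {\em four}, uniformly in $p$. We do not find its exact value.

\subsection{Background}

The positive results on Problem~\ref{prob:main} known to us are
independent of the prime. Basterra--Mandell showed that $BP$ is an
$E_4$-algebra and a retract of $MU_{(p)}$ as such
\cite{basterra-mandell}. Chadwick--Mandell showed that the Quillen
idempotent is a map of $E_2$-algebras \cite{chadwick-mandell}, and
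Hahn--Wilson constructed $E_3$ $MU$-algebra structures on the truncated
Brown--Peterson spectra \cite{hahn-wilson}. These arguments depend on
the evenness of an iterated bar construction, and they stop when odd
classes appear in it. Richter obtained a bound that grows with $p$, but
it concerns Robinson's $n$-stage structures rather than $E_n$-structures
\cite{richter}.

The negative results do depend on the prime. By \cite{lawson, senger}
the spectrum $BP$ is not an $E_{2p^2+4}$-algebra, and it receives no
map of $E_{2p+3}$-algebras from $MU$. Both statements come from power
operations in complex bordism of the kind first calculated by
Johnson--Noel \cite{johnson-noel}. Senger asked whether $c(p)$ is
nevertheless constant. Our main result shows that it is not, and that
the slope in the bound on maps from $MU$ is the correct one.

\begin{thm}[{\ref{thm:bp}, \ref{cor:local}, \ref{prop:upper}}]
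  \label{thm:intro-bp}
  At every prime $p$, the $p$-local Brown--Peterson spectrum admits the
  structure of an $E_{2p-3}$-algebra, and its $p$-completion admits the
  structure of an $E_{2p-3}$ $MU$-algebra. At odd primes,
  \[
    2p-3 \leq c_{MU}(p) \leq 2p+1.
  \]
\end{thm}

This improves on \cite{basterra-mandell} for all $p \geq 5$. The upper
bound is a small refinement of Senger's, and rests on his calculation.

We obtain the lower bound from an $E_\infty$-algebra that approximates
$BP$. Connective approximations were built by Hu--Kriz--May
\cite{hu-kriz-may} and Baker \cite{baker} by attaching cells. Ours is
not connective, and this is what makes it useful: its homotopy can be
calculated completely, and all the unwanted generators lie in negative
degrees. Write $q = 2p-2$.

\begin{thm}[{\ref{thm:R}}]
  \label{thm:intro-R}
  At every prime there is an $E_\infty$-algebra $R$, with a map of
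  homotopy ring spectra $BP \to R$, such that $\pi_* R$ has a complete
  filtration with associated graded ring
  \[
    \mb Z_p[v_1, v_2, \dots] \otimes_{\mb Z_p} T.
  \]
  Here $T$ is an explicit monoid algebra over $\mb Z_p$, of finite
  rank in each degree, which is concentrated in degrees
  $0, -q, -2q, \dots$ and has $T_0 = \mb Z_p$.
\end{thm}

The spectrum $BP^\wedge_p$ is the quotient of $R$ by the negative part
of $T$. If we retain more of $T$ then we retain more commutativity. As
a result, every finite amount of commutativity is available at every
prime after adding finitely many copies of $BP$.

\begin{thm}[{\ref{thm:quotient}, \ref{cor:thick}}]
  \label{thm:intro-thick}
  For every $s \geq 1$ there is an $E_{sq-1}$ $R$-algebra whose
  underlying spectrum is the finite sum
  \[
    \bigoplus_{i=0}^{s-1} \Sigma^{-iq} BP^\wedge_p \otimes_{\mb Z_p}
    T_{-iq}.
  \]
\end{thm}

\subsection{Remarks on the bound}

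This section is motivation, and nothing in it is used later.

The completed Johnson--Wilson spectrum of height $h$ is an
$E_\infty$-algebra with coefficients built from
$v_1, \dots, v_{h-1}$ and $v_h^{\pm 1}$. When $h$ is large, a monomial
of small degree with few factors either involves only the first few
$v_j$ or owes its small degree to a cancellation among the last few. The
simplest cancellation is
\[
  t = v_{h-1}^p / v_h,
\]
whose degree is $-(2p-2)$ regardless of $h$. All other cancellations
have lower degree, and together they span $T$. The number $2p-3$ in
Theorem~\ref{thm:intro-bp} is one less than the distance from $t$ to
the unit.

The element $t$ also suggests why the upper bound is so close. The
first power operation beyond the $p$th power takes $v_j$ to $v_{j+1}$,
up to sign and decomposables. The Cartan formula then predicts that the
$p$th operation takes $t$ to a unit, and that the next one takes
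$v_2 t$ to $v_3$. The degree of $v_2 t$ is that of
$\mb{CP}^{p(p-1)}$, which is exactly the class on which Lawson and
Senger find a power operation with value $v_3$.

\subsection{Further questions}

\begin{prob}
  Decide which of the five values allowed by
  Theorem~\ref{thm:intro-bp} is equal to $c_{MU}(p)$, and compare it
  with $c(p)$.
\end{prob}
The remarks above indicate that the last few steps cannot be made with
$R$-algebras.

Our method does not apply to the truncated Brown--Peterson spectra,
because the generators $v_j$ that must be killed have positive degree.
\begin{prob}
  For fixed $m$ and $n$, is some form of $BP\langle m\rangle$ an
  $E_n$-algebra at all sufficiently large primes?
\end{prob}

The orientation $MU \to BP^\wedge_p$ that we construct is not explicit,
and we do not claim that it is Quillen's. Limits on the commutativity
of $p$-typical orientations are given in \cite{johnson-noel, sukarto}.
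\begin{prob}
  Describe the formal group law of an $E_{2p-3}$-orientation of
  $BP^\wedge_p$.
\end{prob}

\subsection{Outline of proof}

In Section~\ref{sec:ultra} we take an ultraproduct, over the height, of
the categories of perfect modules over completed Johnson--Wilson
spectra. We then complete it at the residue field, which discards
monomials having an unbounded number of factors. A divisibility
argument identifies what is left after killing $v_1, v_2, \dots$ with
the ring $T$. In Section~\ref{sec:R} we use a $t$-structure on the
completed category to obtain $R$ and its filtration. Every step up to
this point preserves $E_\infty$-structures for formal reasons.

In Section~\ref{sec:quot} we realize $BP^\wedge_p$ as the cofiber of a
map to $R$ from a module with cells in dimensions at most $-q$.
Burklund's obstructions to an $E_{q-1}$-structure on this cofiber
\cite{burklund} then lie in negative homotopy groups of a connective
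spectrum. Section~\ref{sec:orient} constructs a map of
$E_{2p+2}$-algebras $MU \to R$, and Section~\ref{sec:bp} assembles the
results.

\subsection{Terminology}

The prime $p$ is fixed and $q = 2p-2$. We write $v_j$ for the
Hazewinkel generators in $\pi_* BP \subset \pi_* MU_{(p)}$, with
$v_0 = p$. We set $B = \mb Z_p[v_1, v_2, \dots]$ and write $B_f$ for
its part of degree $f$. To say that $BP^\wedge_p$ is an $E_n$
$MU$-algebra means that there is an $E_n$ $MU$-algebra whose homotopy
is the polynomial algebra over $\mb Z_p$ on the images of the $v_j$ for
$j \geq 1$.

Smash products and tensor products are both written $\otimes$, and
$\map(X,Y)$ denotes a mapping spectrum. A {\em filtered object} $X$ is
a diagram $\cdots \to X^{f+1} \to X^f \to \cdots$ indexed by $\mb Z$.
We write $X^f / X^g$ for the cofiber of $X^g \to X^f$ and $\gr^f X$ for
$X^f/X^{f+1}$. Filtered objects are tensored by Day convolution, so
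that $\gr$ is symmetric monoidal. A filtered object is {\em complete}
if $\lim_f X^f = 0$.

\subsection{Framework}

We work with $\infty$-categories as in \cite{lurie}, and refer to them
simply as categories. Ultraproducts of categories were brought into
chromatic homotopy theory by Barthel--Schlank--Stapleton \cite{bss},
who fix the height and vary the prime; we do the reverse. The adic
tower of Section~\ref{sec:adic} is a version of the one studied by
Baker--Lazarev \cite{baker-lazarev}, and completion at a dualizable
algebra is treated in general by Mathew--Naumann--Noel \cite{mnn}. We
prove the few facts about these that we need.

The construction of the multiplication on $BP$ has two substantial
inputs: the Goerss--Hopkins--Miller theorem and Burklund's obstruction
theory. The $MU$-algebra structure also uses Wilson's splitting theorem
and the stable Adams conjecture.

\section{Ultraproducts over the height}
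\label{sec:ultra}

\subsection{Completed Johnson--Wilson spectra}

Let $h$ be a positive integer prime to $p$, and let $\wt A_h$ be the
Lubin--Tate spectrum of the Honda formal group of height $h$ over
$\mb F_{p^h}$. Its coefficient ring is
\[
  W(\mb F_{p^h})[\![u_1, \dots, u_{h-1}]\!][u^{\pm 1}], \qquad |u| = 2.
\]
It has a standard map of homotopy ring spectra from $BP$, which sends
$v_j$ to $u_j u^{p^j - 1}$ for $0 < j < h$ and sends $v_h$ to
$u^{p^h-1}$. By the Goerss--Hopkins--Miller theorem
\cite[\S 7]{goerss-hopkins}, $\wt A_h$ is an $E_\infty$-algebra with an
action of the group
\[
  \Delta_h = \mb F_{p^h}^\times \rtimes \Gal(\mb F_{p^h}/\mb F_p).
\]
This action preserves the homotopy class of the map from $BP$, and an
element of $\mb F_{p^h}^\times$ multiplies $u$ by its Teichm\"uller
lift.

\begin{defn}
  The {\em completed Johnson--Wilson spectrum} $A_h$ is the
  $E_\infty$-algebra $(\wt A_h)^{h\Delta_h}$.
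\end{defn}

The order of $\Delta_h$ is prime to $p$, and so $A_h$-cohomology
consists of the invariants in $\wt A_h$-cohomology. Therefore there is
a map of homotopy ring spectra $BP \to A_h$, and
\[
  \pi_* A_h = \mb Z_p[v_1, \dots, v_{h-1}, v_h^{\pm 1}]^\wedge_{\mf m},
  \qquad \mf m = (v_0, v_1, \dots, v_{h-1}),
\]
where the completion is taken in each degree. (See also
\cite{baker-richter}.)

\subsection{Adic towers}
\label{sec:adic}

\begin{defn}
  Suppose $x\co \Sigma^d \one \to \one$ is a map in a stable
  presentably symmetric monoidal category and $w \geq 1$. The filtered
  object $F(x,w)$ is given by $F(x,w)^f = \one$ for $f \leq 0$ and
  \[
    F(x,w)^f = \Sigma^{ad} \one \qquad\text{for }(a-1)w < f \leq aw.
  \]
  The transition map from filtration $aw+1$ to filtration $aw$ is $x$
  for each $a \geq 0$, and the other transition maps are identities.
\end{defn}

This object receives a map from the filtered unit that is an
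equivalence in filtrations $f \leq 0$. Its associated graded consists
of one copy of $\Sigma^{ad} (\one/x)$ in filtration $aw$ for each
$a \geq 0$.

In the category of $A_h$-modules we define
\[
  K_h = \bigotimes_{j=0}^{h-1} A_h/v_j, \qquad
  I_h = \bigotimes_{j=0}^{h-1} F(v_j, 1), \qquad
  C_h^k = I_h^0/I_h^k.
\]
Then $I_h^0 = A_h$, and $\gr^k I_h$ is a finite sum of even shifts of
$K_h$, indexed by the monomials with $k$ factors in
$v_0, \dots, v_{h-1}$. In particular, all of these modules are perfect.
For $m < h$ we also write $Y_{h,m} = \bigotimes_{j=1}^m A_h/v_j$.

\begin{lem}
  \label{lem:adic}
  The following statements hold for all $h$ and all $k \geq 0$.
  \begin{enumerate}
  \item The map $K_h \to K_h \otimes K_h$ induced by $A_h \to K_h$ has
    a retraction.
  \item The map $K_h \otimes I_h^{k+1} \to K_h \otimes I_h^k$ is null.
  \item The image of $\pi_* A_h \to \pi_*(Y_{h,m} \otimes C_h^k)$ is
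    the quotient $\pi_* A_h/(\mf m^k, v_1, \dots, v_m)$. It contains
    the image of $\pi_*(Y_{h,m} \otimes C_h^{k+1})$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $x = v_j$ with $j < h$. Multiplication by $x$ on $A_h/x$ is zero
  on the bottom cell, and so it comes from an element of
  $\pi_{2|x|+1}(A_h/x) = 0$. It is therefore null. Consequently
  $A_h/x \to A_h/x \otimes A_h/x$ has a retraction, and tensoring these
  retractions together proves the first statement.

  It also follows that the filtered module $A_h/x \otimes F(x,1)$ has
  null transition maps in filtrations $f \geq 0$. It is therefore the
  sum of $A_h/x$, placed in filtrations $f \leq 0$, and of filtered
  modules that are each concentrated in a single positive filtration.
  Suppose that $V$ is concentrated in filtration $i > 0$ and that $Z$
  is constant in filtrations $f \leq 0$. Then
  \[
    (V \otimes Z)^f \simeq V^i \otimes \gr^{f-i} Z.
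  \]
  Hence $V \otimes Z$ vanishes in filtration $0$ and all of its
  transition maps are null.

  Now let $S \subset \{0, \dots, h-1\}$ and
  $Y_S = \bigotimes_{j \in S} A_h/v_j$. Applying the previous paragraph
  once for each $j \in S$ gives a splitting
  \[
    Y_S \otimes I_h \simeq P \oplus N, \qquad
    P = Y_S \otimes \bigotimes_{j \notin S} F(v_j,1),
  \]
  where $N^0 = 0$ and the transition maps of $N$ are null. If $S$
  contains every index then $P^k = 0$ for $k > 0$, which proves the
  second statement.

  In general $\gr^i P$ is a sum of even shifts of $K_h$, one for each
  monomial with $i$ factors in the $v_j$ for $j \notin S$. Such a
  monomial lifts from $\pi_* Y_S$ to $\pi_* P^i$, and the lift maps to
  the generator of the corresponding summand. The $v_j$ form a regular
  sequence, and so induction on $k$ shows that
  \[
    \pi_*(P^0/P^k) \cong \pi_* Y_S/\mf m^k.
  \]
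  We have $Y_S \otimes C_h^k \simeq P^0/P^k \oplus \Sigma N^k$, and the
  transition maps are null on the second summand. Taking
  $S = \{1, \dots, m\}$ gives the third statement.
\end{proof}

\subsection{The completed ultraproduct}

Choose a nonprincipal ultrafilter $\mc U$ on the set of positive
integers prime to $p$, and define
\[
  \mc C = \colim_{U \in \mc U} \prod_{h \in U} \Perf(A_h).
\]
This is a small stable symmetric monoidal category in which every
object is dualizable. Its objects are represented by sequences
$X = (X_h)$ of perfect modules, and
\[
  \pi_d \map(X,Y) = \prod_{\mc U} \pi_d \map(X_h, Y_h)
\]
is an ultraproduct of abelian groups.

The category $\Ind(\mc C)$ is presentably symmetric monoidal and has
compact unit $\one = (A_h)$. The functor
\[
  \Gamma(X) = \map(\one, X)
\]
is lax symmetric monoidal and preserves limits and colimits, and there
is a map of $E_\infty$-algebras $\prod_h A_h \to \Gamma(\one)$. The
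sequences from Section~\ref{sec:adic} define an object $K$ and towers
$I^k$ and $C^k = \one/I^k$ in $\mc C$. Each $v_j$ defines an element of
$\pi_* \Gamma(\one)$.

\begin{prop}
  \label{prop:completion}
  For $X \in \Ind(\mc C)$, the map
  \[
    X \to LX = \lim_k\, (X \otimes C^k)
  \]
  is the Bousfield localization of $X$ with respect to $K$.
\end{prop}

\begin{proof}
  Any object $K \otimes V$ is $K$-local. Indeed, if $K \otimes Z = 0$
  then the composite of a map $Z \to K \otimes V$ with
  $K \otimes V \to K \otimes K \otimes V$ factors through zero, and the
  second map has a retraction by Lemma~\ref{lem:adic}. For each $i$ we
  have $\gr^i I \simeq K \otimes V_i$, where $V_i$ is a sequence of
  graded free modules of finite rank. Thus $X \otimes C^k$ is a finite
  extension of $K$-local objects, and $LX$ is $K$-local.

  The fiber of $X \to LX$ is $\lim_k (X \otimes I^k)$. As $K$ is
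  dualizable, the tensor product of this fiber with $K$ is
  $\lim_k (K \otimes X \otimes I^k)$. The maps in this tower are null
  by Lemma~\ref{lem:adic}, and so its limit is zero.
\end{proof}

We write $\mc D$ for the category of $K$-local objects. The $K$-acyclic
objects form a tensor ideal, so $\mc D$ is presentably symmetric
monoidal and $L\co \Ind(\mc C) \to \mc D$ is symmetric monoidal. The
unit of $\mc D$ is $L\one$, and $\map(L\one, X) = \Gamma(X)$ for $X$ in
$\mc D$.

\subsection{Monomials at infinite height}

\begin{defn}
  \label{def:T}
  Let $\mc A$ be the monoid of finitely supported sequences
  $a = (a_1, a_2, \dots)$ of nonnegative integers for which
  \[
    e(a) = \sum_i a_i p^{-i}
  \]
  is an integer. Write $|a| = \sum a_i$. The ring $T$ is the monoid
  algebra $\mb Z_p[\mc A]$, graded by placing the basis element $t^a$
  in degree $-2(|a| - e(a))$.
\end{defn}

\begin{lem}
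  \label{lem:T}
  If $a \in \mc A$ then $a_i = 0$ for $i > |a|$. If $a \neq 0$ then the
  degree of $t^a$ is a negative multiple of $q$. The ring $T$ has
  finite rank in each degree.
\end{lem}

\begin{proof}
  Let $i$ be the largest index with $a_i \neq 0$. We show that
  $|a| \geq i$ by induction on $i$, the case $i=1$ being clear. Since
  $e(a)$ is an integer, $p$ divides $a_i$. If $i > 1$, we replace $a_i$
  by $0$ and add $a_i/p$ to $a_{i-1}$. This gives an element of $\mc A$
  with largest index $i-1$ and a smaller value of $|a|$, which
  completes the induction.

  The integer $|a| - e(a) = \sum a_i(1 - p^{-i})$ is divisible by $p-1$
  in $\mb Z[1/p]$, and hence in $\mb Z$. It is also at least
  $(1 - 1/p)|a|$. This proves the second statement. It also shows that
  the degree bounds $|a|$, which in turn bounds the support of $a$.
\end{proof}

For $a \in \mc A$ and all sufficiently large $h$, the monomial
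\begin{equation}
  \label{eq:monomial}
  v_h^{-e(a)} \prod_i v_{h-i}^{a_i} \in \pi_* A_h
\end{equation}
has degree
\[
  2\sum_i a_i(p^{h-i} - 1) - 2e(a)(p^h - 1) = -2(|a| - e(a)).
\]
This is independent of $h$, and so the monomials \eqref{eq:monomial}
define an element of $\pi_* \Gamma(\one)$. Sending $t^a$ to this element
gives a map of graded rings $T \to \pi_* \Gamma(\one)$.

Define $Y$ to be the object obtained by killing each individual $v_j$
for $j \geq 1$:
\[
  Y = \colim_m \bigotimes_{j=1}^m \one/v_j \in \Ind(\mc C).
\]
The following calculation is the heart of the paper.

\begin{prop}
  \label{prop:T}
  The composite $T \to \pi_* \Gamma(\one) \to \pi_* \Gamma(LY)$ is an
  isomorphism.
\end{prop}

\begin{proof}
  We have $\Gamma(LY) = \lim_k \Gamma(Y \otimes C^k)$ and
  \[
    \pi_d \Gamma(Y \otimes C^k) = \colim_m \prod_{\mc U}
    \pi_d(Y_{h,m} \otimes C_h^k).
  \]
  By Lemma~\ref{lem:adic} this group has a subgroup
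  \[
    D_{d,k} = \colim_m \prod_{\mc U}
    \left(\pi_* A_h/(\mf m^k, v_1, \dots, v_m)\right)_d
  \]
  that contains the image of $\pi_d \Gamma(Y \otimes C^{k+1})$. The two
  towers of groups are therefore pro-isomorphic. The maps
  $D_{d,k+1} \to D_{d,k}$ are surjective, and so the Milnor sequence
  gives $\pi_d \Gamma(LY) = \lim_k D_{d,k}$. This vanishes when $d$ is
  odd.

  Fix $d = 2\delta$ and $k \geq 1$. Choose $m$ with
  $p^{m+1} > |\delta| + 2k$, and then $h > m+k$ with
  $p^h - 1 \geq 2|\delta|$. The degree-$d$ part of
  $\pi_* A_h/(\mf m^k, v_1, \dots, v_m)$ is a sum of cyclic groups. It
  has one summand $\mb Z/p^{k - |c|}$ for each monomial
  \[
    v_h^{-e} \prod_{m < j < h} v_j^{c_j}
  \]
  of degree $d$ with $e \in \mb Z$ and $|c| = \sum c_j < k$. The
  condition on the degree is
  \[
    \sum_j c_j (p^j - 1) - e(p^h - 1) = \delta.
  \]
  It implies $|e| \leq \tfrac{1}{2} + \tfrac{k}{p} \leq k$, and it can
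  be rewritten as
  \[
    \sum_j c_j p^j - e p^h = \delta + |c| - e.
  \]
  The left-hand side is divisible by $p^{m+1}$, while the right-hand
  side has absolute value at most $|\delta| + 2k < p^{m+1}$. Both sides
  must be zero. Setting $a_i = c_{h-i}$, we find that $a \in \mc A$,
  that $e = e(a)$, and that our monomial is \eqref{eq:monomial}.
  Conversely, any $a \in \mc A$ with $|a| < k$ is supported on indices
  less than $k$ by Lemma~\ref{lem:T}. Since $h > m+k$, its monomial
  \eqref{eq:monomial} does not involve $v_1, \dots, v_m$.

  The group in question is therefore finite and independent of $m$ and
  $h$ in this range. A finite group is its own ultrapower, and so
  \[
    D_{d,k} = \bigoplus \mb Z/p^{k-|a|} \cdot t^a,
  \]
  where the sum is over those $a$ with $|a| < k$ such that $t^a$ has
  degree $d$. There are finitely many $t^a$ in degree $d$, and so the
  limit over $k$ is $T_d$.
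\end{proof}

\section{An $E_\infty$-algebra of infinite height}
\label{sec:R}

\subsection{The Whitehead filtration of the unit}

Let $\mc D_{\geq 0}$ be the smallest full subcategory of $\mc D$ that
contains $L\one$ and is closed under colimits and extensions. This is
the connective part of a $t$-structure \cite[1.4.4.11]{lurie}, and it is
closed under tensor products. An object $X$ lies in $\mc D_{\leq f}$ if
and only if $\pi_d \Gamma(X) = 0$ for all $d > f$.

The filtered objects $X$ of $\mc D$ satisfying $X^f \in \mc D_{\geq f}$
for all $f$ include the unit and are closed under Day convolution. The
right adjoint to their inclusion is given by
$X^f \mapsto \tau_{\geq f} X^f$, and it is therefore lax symmetric
monoidal. Applying it to the constant filtration on $L\one$, we find
that the Whitehead tower $\tau_{\geq \bullet} L\one$ is a commutative
algebra in filtered objects of $\mc D$.

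\begin{defn}
  The filtered $E_\infty$-algebra $\bR$ is the completion of the
  filtered spectrum $\Gamma(\tau_{\geq \bullet} L\one)$. We write $R$
  for the $E_\infty$-algebra $\bR^0$.
\end{defn}

Completion of filtered spectra is a symmetric monoidal localization
that does not change $\gr$. Since $\tau_{\geq 0} L\one = L\one$, there
are maps of $E_\infty$-algebras
\begin{equation}
  \label{eq:toR}
  \prod_h A_h \to \Gamma(\one) \to \Gamma(L\one) \to R.
\end{equation}
In particular, the maps $BP \to A_h$ give a map of homotopy ring
spectra $BP \to R$.

The map $\pi_f \Gamma(\tau_{\geq f} L\one) \to \pi_f \Gamma(L\one)$ is
an isomorphism, because the cofiber of $\tau_{\geq f} L\one \to L\one$
lies in $\mc D_{\leq f-1}$. Each monomial in the $v_j$ of degree $f$
thus has a unique lift to $\pi_f \Gamma(\tau_{\geq f} L\one)$, and by
uniqueness these lifts are multiplicative. We obtain a map of bigraded
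rings
\begin{equation}
  \label{eq:gr}
  B \otimes_{\mb Z_p} T \to \pi_* \gr \bR,
\end{equation}
where $B_f$ has filtration $f$ and $T$ has filtration $0$.

\subsection{The associated graded}

\begin{thm}
  \label{thm:R}
  The map \eqref{eq:gr} is an isomorphism. In particular, $\pi_* R$ has
  a complete filtration with associated graded ring
  $B \otimes_{\mb Z_p} T$.
\end{thm}

\begin{proof}
  We give an explicit model for the Whitehead tower. Consider the
  filtered object
  \[
    W = \colim_m \bigotimes_{j=1}^m F(v_j, |v_j|)
  \]
  of $\Ind(\mc C)$, which is constant with value $\one$ in filtrations
  $f \leq 0$. Each term $F(v_j, |v_j|)^f$ has the form $\Sigma^g \one$
  with $g \geq f$. By the formula for Day convolution, $W^f$ is a
  colimit of objects of this form, and so $LW^f \in \mc D_{\geq f}$.

  On the other hand, $\gr$ is symmetric monoidal and preserves
  colimits. Therefore
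  \[
    \gr^f LW \simeq \bigoplus_{|\mu| = f} \Sigma^f LY,
  \]
  where the sum is over the finitely many monomials $\mu$ of degree $f$
  in $v_1, v_2, \dots$. By Proposition~\ref{prop:T} and
  Lemma~\ref{lem:T} this object lies in $\mc D_{\leq f}$. It follows
  that the cofiber of $LW^f \to L\one$ lies in $\mc D_{\leq f-1}$.
  Thus $LW$ is the Whitehead tower of $L\one$.

  In filtration zero this identifies $\tau_{\leq 0} L\one$ with $LY$.
  By Proposition~\ref{prop:T}, the ring map $T \to \pi_* \gr^0 \bR$ is
  an isomorphism.

  A monomial $\mu$ of degree $f$ has an evident lift
  $\Sigma^f \one \to W^f$, and the image of this lift in $\gr^f W$ is
  the unit of the summand indexed by $\mu$. These lifts therefore
  exhibit $\gr^f LW$ as the truncation $\tau_{\leq f}$ of
  $\bigoplus_\mu \Sigma^f L\one$. Multiplication by the lifts defines a
  map
  \[
    \bigoplus_{|\mu| = f} \Sigma^f \tau_{\leq 0} L\one \to \gr^f LW
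  \]
  under $\bigoplus_\mu \Sigma^f L\one$. Its source is the same
  truncation, and so it is an equivalence. Applying $\Gamma$ shows that
  $\pi_* \gr^f \bR$ is the free $T$-module on the monomials of degree
  $f$, as desired.

  Finally, $\bR$ is complete and $\pi_* \gr \bR$ is concentrated in
  even degrees, which gives the statement about $\pi_* R$.
\end{proof}

\section{Quotients}
\label{sec:quot}

\subsection{Cellular modules}

Let $\mc G$ be the category of complete filtered $\bR$-modules. It is
stable and presentably symmetric monoidal, with colimits and tensor
products formed by completing the usual ones. The functor $\gr$
preserves colimits in $\mc G$. For $X \in \mc G$ we have
\[
  \map(\bR, X) = X^0 \simeq \lim_f X^0/X^f,
\]
and $X \mapsto X^0$ is a lax symmetric monoidal functor to $R$-modules.

We say that $X$ is {\em cellular} if it is built from the objects
$\Sigma^d \bR$ by colimits, with no shifts of filtration, and we write
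$M(X)$ for the graded $T$-module $\pi_* \gr^0 X$. For cellular $X$ the
map $\gr \bR \otimes_{\gr^0 \bR} \gr^0 X \to \gr X$ is an equivalence,
since this holds for $X = \bR$. By Theorem~\ref{thm:R} we obtain
\begin{equation}
  \label{eq:cellular}
  \pi_d \gr^f X \cong B_f \otimes_{\mb Z_p} M(X)_{d-f}.
\end{equation}

For the rest of this section we fix $s \geq 1$, and we let
$J \subset T$ be the ideal of elements in degrees at most $-sq$.

\begin{prop}
  \label{prop:cells}
  There is a cofiber sequence $\mc I \to \bR \to \bQ$ of cellular
  objects of $\mc G$ with the following properties.
  \begin{enumerate}
  \item The map $T \to M(\bQ)$ is surjective with kernel $J$.
  \item The object $\mc I$ is the colimit of a sequence
    $0 = \mc I_0 \to \mc I_1 \to \cdots$ in which each cofiber
    $\mc I_j/\mc I_{j-1}$ is a sum of objects $\Sigma^d \bR$ with
    $d \leq -sq$.
  \end{enumerate}
\end{prop}

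\begin{proof}
  Let $\overline T$ be the part of $T$ in negative degrees. Both
  $\overline T$ and $J$ are free over $\mb Z_p$, and so the normalized
  bar construction gives a resolution
  $\cdots \to F_2 \to F_1 \to J$ by free $T$-modules, with
  \[
    F_j = T \otimes \overline T^{\otimes (j-1)} \otimes J.
  \]
  The module $F_j$ is concentrated in even degrees at most
  $-(s+j-1)q$. Put $Z_1 = J$ and define $Z_j$ for $j > 1$ by the exact
  sequences
  \[
    0 \to Z_{j+1} \to F_j \to Z_j \to 0.
  \]

  We will construct cellular objects $\bR = X_0 \to X_1 \to \cdots$
  such that $T \to M(X_j)$ is an isomorphism in degrees greater than
  $-sq$, and such that the submodule of $M(X_j)$ in degrees at most
  $-sq$ is isomorphic to $\Sigma^j Z_{j+1}$. These conditions hold for
  $j = 0$.

  Suppose that we have $X_{j-1}$. Choose a homogeneous basis of
  $\Sigma^{j-1} F_j$, and let $z \in \Sigma^{j-1} Z_j \subset
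  M(X_{j-1})$ be the image of a basis element. Its degree $d$ satisfies
  \[
    d \leq -(s+j-1)q + (j-1) \leq -sq, \qquad d \equiv j-1 \pmod 2.
  \]
  We claim that $z$ lifts from $\pi_d (X_{j-1}^0/X_{j-1}^1)$ to
  $\pi_d X_{j-1}^0$. By \eqref{eq:cellular}, the successive
  obstructions lie in the groups
  \[
    \pi_{d-1} \gr^f X_{j-1} = B_f \otimes M(X_{j-1})_{d-1-f}, \qquad
    f \geq 1.
  \]
  If $f$ is odd then $B_f = 0$. If $f$ is even then $d-1-f$ is less
  than $-sq$ and has the parity of $j$, while $\Sigma^{j-1} Z_j$ is
  concentrated in degrees with the parity of $j-1$. All the
  obstructions vanish, and the claim follows from completeness.

  These lifts define a map $P_j \to X_{j-1}$, where $P_j$ is a sum of
  objects $\Sigma^d \bR$ with $d \leq -sq$. On applying $M$ it becomes
  the composite
  $\Sigma^{j-1} F_j \to \Sigma^{j-1} Z_j \subset M(X_{j-1})$. Let $X_j$
  be its cofiber. We then have an exact sequence
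  \[
    0 \to T/J \to M(X_j) \to \Sigma^j Z_{j+1} \to 0.
  \]
  The left-hand term lies in degrees greater than $-sq$ and the
  right-hand term lies in degrees at most $-sq$. This completes the
  inductive step.

  The map $M(X_{j-1}) \to M(X_j)$ is zero in degrees at most $-sq$, and
  so $\bQ = \colim X_j$ has $M(\bQ) = T/J$. Let $\mc I_j$ be the fiber
  of $\bR \to X_j$. Then $\mc I_j/\mc I_{j-1} \simeq P_j$, and the
  colimit of the $\mc I_j$ is the fiber of $\bR \to \bQ$.
\end{proof}

\begin{cor}
  \label{cor:homotopy}
  The homotopy of $\bQ^0$ is a free $B$-module on the images of those
  $t^a$ whose degree is at least $-(s-1)q$. In particular, it vanishes
  below degree $-(s-1)q$.
\end{cor}

\begin{proof}
  By \eqref{eq:cellular} we have $\pi_* \gr \bQ = B \otimes T/J$. This
  is concentrated in even degrees, and only finitely many filtrations
  contribute to each degree. As $\bQ$ is complete, the products of the
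  indicated $t^a$ with monomials in the $v_j$ form a $\mb Z_p$-basis of
  $\pi_* \bQ^0$.
\end{proof}

\subsection{Obstructions to commutativity}

We recall Burklund's obstruction theory for quotients.

\begin{thm}[{\cite[2.4, 2.7]{burklund}}]
  \label{thm:burklund}
  Let $\mc I \to \one \to Q$ be a cofiber sequence in a stable
  symmetric monoidal category, and let $n \geq 1$. Suppose that
  \[
    \pi_0 \map\left(\Sigma^{-2-n-c}(\Sigma^{n+1} \mc I)^{\otimes r},
      Q\right) = 0
  \]
  for all $r \geq 2$ and $0 \leq c \leq (n-1)(r-1)$. Then $Q$ admits
  the structure of an $E_n$-algebra with unit the given map
  $\one \to Q$.
\end{thm}

The result is stated there for categories compactly generated by the
tensor powers of $\mc I$. As in \cite[1.6]{burklund}, the general case
follows by passing to the Ind-completion of the stable subcategory that
these tensor powers generate.

\begin{thm}
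  \label{thm:quotient}
  The $R$-module $\bQ^0$ admits the structure of an $E_{sq-1}$
  $R$-algebra, with unit the map $R \to \bQ^0$.
\end{thm}

\begin{proof}
  It suffices to make $\bQ$ into an $E_n$-algebra in $\mc G$ for
  $n = sq-1$. The filtration on $\mc I$ from
  Proposition~\ref{prop:cells} induces an exhaustive increasing
  filtration on $\mc I^{\otimes r}$. Its layers are sums of objects
  $\Sigma^d \bR$ with $d \leq -rsq$. By Corollary~\ref{cor:homotopy},
  the spectrum $\map(\Sigma^d \bR, \bQ) = \Sigma^{-d} \bQ^0$ has no
  homotopy below degree $rsq - (s-1)q$ for such $d$. Passing to the
  limit, and allowing for $\lim^1$, we find that
  \[
    \pi_i \map(\mc I^{\otimes r}, \bQ) = 0 \qquad\text{for }
    i < rsq - sq + q - 1.
  \]
  The groups in Theorem~\ref{thm:burklund} are these homotopy groups in
  the degrees
  \[
    i = (n+1)r - n - 2 - c \leq rsq - sq - 1.
  \]
  Therefore they all vanish.
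\end{proof}

\section{Complex orientations}
\label{sec:orient}

\subsection{Background}

Let $\ell$ be the Adams summand of $ku_{(p)}$, let
$bu = \tau_{\geq 2} ku$, and write $\ell_N = \Omega^\infty \Sigma^N \ell$.
We use three known results.

\begin{thm}[{\cite[3.5]{acb}; see also \cite{chadwick-mandell}}]
  \label{thm:thom}
  Let $A$ be an $E_\infty$-algebra, and let
  $j_A\co bu \to \Sigma gl_1 A$ be the map induced by the stable
  $J$-homomorphism. If the resulting map of spaces
  \[
    \Omega^\infty \Sigma^N bu \to \Omega^\infty \Sigma^{N+1} gl_1 A
  \]
  is nullhomotopic, then there is a map of $E_N$-algebras $MU \to A$.
\end{thm}

\begin{thm}[{\cite{wilson1, wilson2}}]
  \label{thm:wilson}
  For even $N$ with $0 < N \leq 2p+2$, the homology
  $H_*(\ell_N; \mb Z_{(p)})$ is free and concentrated in even degrees.
\end{thm}

\begin{thm}[{Stable Adams conjecture, \cite{bhattacharya-kitchloo}}]
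  \label{thm:adams}
  For any prime $r \neq p$, the $p$-local stable $J$-homomorphism is
  invariant up to homotopy under precomposition with the Adams
  operation $\psi^r$.
\end{thm}

Quinn--Zhu showed that an even periodic $E_\infty$-algebra has an
$E_6$-orientation \cite{quinn-zhu}. The next argument is a $p$-local
version of their use of periodicity.

\subsection{Orientations at finite and infinite height}

\begin{prop}
  \label{prop:orient}
  For each $h$ prime to $p$ there is a map of $E_{2p+2}$-algebras
  $MU \to A_h$.
\end{prop}

\begin{proof}
  Set $N = 2p+2$ and $X = \Omega^\infty \Sigma^N bu$, and write $g(A)$
  for the $p$-localization of $gl_1 A$. By Theorem~\ref{thm:thom} we
  must show that the class in $(gl_1 A_h)^{N+1}(X)$ determined by
  $j_{A_h}$ is zero.

  We first reduce to $g(\wt A_h)$. The ring $\pi_0 A_h$ is a complete
  local ring with residue field $\mb F_p$, and so the fiber of
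  $gl_1 A_h \to g(A_h)$ is the Eilenberg--Mac Lane spectrum of
  $\mb F_p^\times$. The space $X$ is $(N+1)$-connected, and so we may
  replace $gl_1 A_h$ by $g(A_h)$. Since $\Delta_h$ has order prime to
  $p$, the spectrum $g(\wt A_h)^{h\Delta_h}$ is a retract of
  $g(\wt A_h)$ whose homotopy groups are the invariants. The map from
  $g(A_h)$ to this retract is an isomorphism on homotopy groups. It
  therefore suffices to show that our class vanishes in
  $g(\wt A_h)^{N+1}(X)$.

  The spectrum $\wt A_h$ is $2$-periodic, and so the $J$-homomorphism
  $ku \to pic(\wt A_h)$ is zero on $\pi_0$. It lifts to
  $\Sigma gl_1 \wt A_h$, and localizing the lift gives a map
  \[
    \theta\co ku_{(p)} \to \Sigma g(\wt A_h)
  \]
  that extends the localization of $j_{\wt A_h}$.

  Write $ku_{(p)} \simeq \ell \oplus V$, where $V$ is the sum of the
  $\Sigma^{2i} \ell$ for $1 \leq i \leq p-2$. Choose a prime $r \neq p$
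  that generates $\mb F_p^\times$. The operation $\psi^r - 1$ acts on
  $\pi_{2i}$ by $r^i - 1$, which is a unit unless $p-1$ divides $i$.
  Therefore the map
  \[
    \tau_{\geq 2} \ell \oplus V \to bu_{(p)},
  \]
  given by the inclusion on the first summand and by $\psi^r - 1$ on
  the second, is an equivalence. By Theorem~\ref{thm:adams} its
  composite with $\theta$ is null on $V$. Hence the restriction of
  $\theta$ to $bu_{(p)}$ factors through $\theta|_\ell$.

  Our class is thus pulled back from a map
  $\ell_N \to \Omega^\infty \Sigma^{N+1} g(\wt A_h)$. The homotopy
  groups of the target are $p$-local and concentrated in odd degrees.
  By Theorem~\ref{thm:wilson}, every obstruction to a nullhomotopy of
  this map lies in a zero group.
\end{proof}

Taking the product over $h$ and composing with \eqref{eq:toR}, we obtain
the following.

\begin{cor}
  \label{cor:orient}
  There is a map of $E_{2p+2}$-algebras $MU \to R$.
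\end{cor}

\section{Application to the Brown--Peterson spectrum}
\label{sec:bp}

\subsection{Existence}

We write $Q_s$ for the $E_{sq-1}$ $R$-algebra $\bQ^0$ of
Theorem~\ref{thm:quotient}.

\begin{cor}
  \label{cor:thick}
  As a spectrum, $Q_s$ is the sum of the $\Sigma^{|t^a|} BP^\wedge_p$
  over those $a \in \mc A$ with $|t^a| \geq -(s-1)q$.
\end{cor}

\begin{proof}
  The map $BP \to R$ and the elements $t^a \in \pi_* Q_s$ give a map
  \[
    \bigoplus_a \Sigma^{|t^a|} BP \to Q_s
  \]
  from a finite sum. By Corollary~\ref{cor:homotopy}, on each homotop  group it is the $p$-completion of a finitely generated free
  $\mb Z_{(p)}$-module. Thus the target is the $p$-completion of the
  source.
\end{proof}

\begin{thm}
  \label{thm:bp}
  The spectrum $BP^\wedge_p$ admits the structure of an $E_{2p-3}$
  $MU$-algebra.
\end{thm}

\begin{proof}
  Take $s = 1$. By Corollary~\ref{cor:thick}, the map of homotopy ring
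  spectra $BP \to R \to Q_1$ identifies $Q_1$ with $BP^\wedge_p$, and
  $Q_1$ is an $E_{2p-3}$ $R$-algebra. The map $MU \to R$ of
  Corollary~\ref{cor:orient} is in particular a map of
  $E_{2p-2}$-algebras. Restriction along it is therefore lax
  $E_{2p-3}$-monoidal, and makes $Q_1$ an $E_{2p-3}$ $MU$-algebra.

  The formal group law of this orientation is strictly isomorphic to
  the one coming from $BP \to Q_1$. The two images of $v_j$ are then
  congruent modulo $(p, v_1, \dots, v_{j-1})$, and so the images under
  the new orientation are also polynomial generators.
\end{proof}

\begin{cor}
  \label{cor:local}
  The usual multiplication on the $p$-local spectrum $BP$ lifts to the
  structure of an $E_{2p-3}$-algebra.
\end{cor}

\begin{proof}
  Let $P$ be the free $E_\infty$ $H\mb Q$-algebra on classes in degrees
  $|v_j|$ for $j \geq 1$. The elements $v_j \in \pi_* R$ define a map
  of $E_\infty$-algebras $P \to R[1/p]$, and hence a map of
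  $E_{2p-3}$-algebras $P \to Q_1[1/p]$. On homotopy groups this is the
  inclusion $\mb Q[v_1, v_2, \dots] \subset B[1/p]$. Form the pullback
  \[
    Q' = Q_1 \times_{Q_1[1/p]} P
  \]
  of $E_{2p-3}$-algebras. The Mayer--Vietoris sequence gives
  $\pi_* Q' = \mb Z_{(p)}[v_1, v_2, \dots]$.

  A map to a rational spectrum is determined by its effect on homotopy
  groups. Therefore the maps $BP \to Q_1$ and
  $BP \to H\mb Q \otimes BP \simeq P$ agree in $Q_1[1/p]$, and they
  lift to a map $BP \to Q'$ that is an isomorphism on homotopy groups.
  Every map $\Sigma BP \otimes BP \to Q_1[1/p]$ is null for degree
  reasons, and so the multiplicativity of this equivalence can be
  checked in $Q_1$ and in $P$, where it holds by construction.
\end{proof}

\begin{rmk}
  Section~\ref{sec:orient} was needed only for the action of $MU$. The
  multiplication on $Q_1$ and Corollary~\ref{cor:local} do not depend
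  on it.
\end{rmk}

\subsection{The upper bound}

We now assume that $p$ is odd and write $H = H\mb F_p$. The K\"unneth
spectral sequence for $\pi_*(H \otimes_{MU} H)$ degenerates at
\[
  \Tor^{\pi_* MU}(\mb F_p, \mb F_p),
\]
which is an exterior algebra on $\sigma p$ and on the suspensions of
polynomial generators of $\pi_* MU$. For $y \in \pi_* MU$ of positive
degree we write $\sigma y$ for the corresponding class of filtration
one. Senger's calculation is the following.

\begin{thm}[{\cite[3.3]{senger}}]
  \label{thm:senger}
  In $\pi_*(H \otimes_{MU} H)$ we have
  $Q^{p^2+1}\left(\sigma [\mb{CP}^{p(p-1)}]\right) = -\sigma v_3$.
\end{thm}

The argument below is that of \cite[4.4.7]{lawson} and \cite{senger}.
We gain one over their bound because an $MU$-algebra structure is
stronger than a map from $MU$.

\begin{prop}
  \label{prop:upper}
  At odd primes, $BP^\wedge_p$ does not admit the structure of an
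  $E_{2p+2}$ $MU$-algebra.
\end{prop}

\begin{proof}
  Suppose that $A$ is such an algebra. Truncation gives a map
  $A \to H$ of $E_{2p+2}$ $MU$-algebras, and hence a map of $E_{2p+2}$
  $H$-algebras
  \[
    \phi\co H \otimes_{MU} A \to H \otimes_{MU} H.
  \]
  The kernel of $\mb Z_p \otimes \pi_* MU \to \pi_* A$ is generated by
  polynomial generators $x_i$ of degree $2i$, one for each $i$ not of
  the form $p^k - 1$. On K\"unneth spectral sequences, $\phi$ therefore
  induces the inclusion of the exterior subalgebra on the
  $\sigma x_i$. It follows that both spectral sequences degenerate,
  that $\sigma v_3$ is not in the image of $\phi_*$, and that
  $y = \sigma [\mb{CP}^{p(p-1)}]$ is in the image of $\phi_*$.

  The operation $Q^s$ is defined on a class $y$ in an $E_n$
  $H$-algebra, and is natural for maps of $E_n$ $H$-algebras, whenever
  $2s - |y| \leq n-1$ \cite[III.3.1, III.3.3]{bmms}. In our case
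  \[
    2(p^2+1) - (2p(p-1) + 1) = 2p+1,
  \]
  so $Q^{p^2+1}$ is the top operation for $n = 2p+2$. Thus
  $Q^{p^2+1} y$ is in the image of $\phi_*$, contradicting
  Theorem~\ref{thm:senger}.
\end{proof}

Together, Theorem~\ref{thm:bp}, Corollary~\ref{cor:local}, and
Proposition~\ref{prop:upper} prove Theorem~\ref{thm:intro-bp}.

\end{document}
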